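\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ThmIntro}{Theorem}
\renewcommand{\theThmIntro}{\Alph{ThmIntro}}
\theoremstyle{definition}
\newtheorem{defnprop}[thm]{Definition-Proposition}
\newtheorem{setup}[thm]{Setup}
\newtheorem{DefIntro}[ThmIntro]{Definition}
\numberwithin{equation}{section}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\cat}[1]{\mathcal{#1}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BS}{\mathbb{S}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bZ}{\mathbf{Z}}
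\newcommand{\fs}{\mathfrak{s}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Idem}{Idem}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Negative $K$-groups depend on the enhancement}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Grothendieck group of a stable $\infty$-category can be read off from its triangulated homotopy category, and Antieau conjectured that the same is true of the negative $K$-groups. We disprove the conjecture.

Over every field of positive characteristic, and for every $r\geq 10$, we construct two dg categories whose homotopy categories are triangle equivalent but whose groups $K_{-r}$ are not isomorphic. The higher forms of the conjecture fail too: for $r\geq 5$, the least $m$ such that the homotopy $m$-category always determines $K_{-r}$ lies between $r-1$ and $r+2$.

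The proof works in a category of bimodules. Its main step is an additivity formula, with an error term of bounded length, for topological Hochschild homology with coefficients.
\end{abstract}

\maketitle

\section{Introduction}

The group $K_0$ of a stable $\infty$-category depends only on its triangulated homotopy category. Schlichting showed that this is false for $K_4$ \cite{Sch02}. The negative $K$-groups lie between these two cases. Each of them is the Grothendieck group of a triangulated category, but that category is constructed from an enhancement \cite{Sch06}.

Antieau conjectured that the enhancement makes no difference. More generally, he conjectured that the truncation $\tau_{\leq m-1}K$ of non-connective $K$-theory depends only on the homotopy $m$-category with its stable structure \cite[Sec.~8]{Ant}. For $m=1$, this says that the negative $K$-groups are invariants of triangulated categories. Raptis proved the connective form of the conjecture \cite{Rap}. To our knowledge, the negative degrees have remained open.

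We disprove the conjecture for every $m$. We also determine, up to an additive constant, how much of the enhancement a given negative $K$-group needs.

Our argument has a parallel in a paper of Fedele, J{\o}rgensen and Shah \cite{FJS}. They work relative to a contravariantly finite subcategory which need not be rigid, and they control the resulting index by showing it to be additive up to an error term. We work one categorical level higher, for bimodules, with an equivariant Hochschild invariant in place of the index. The relative structure is theirs; the additivity formula we need is a different one, and is proved here.

See \cite{HTT,HA} for $\infty$-categories, \cite{BGT,Sch06} for non-connective $K$-theory, and \cite{NS} for the Tate diagonal. Among related results, Dugger and Shipley showed that derived equivalent rings have the same $K$-theory \cite{DS}, and Rizzardo and Van den Bergh found non-unique enhancements over a field \cite{RVdB}. Efimov determined the range of negative degrees in which the heart of a bounded t-structure computes $K$-theory \cite{Efi}. That result compares a category with the derived category of its heart, whereas we compare two enhancements of one triangulated category.

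\subsection{The definition of the skeletal triangle}
Let $k$ be a field of characteristic $p>0$ and let $\cat{C}$ be a $k$-linear stable category. A \emph{bimodule} is a functor $\cat{C}^{\op}\times\cat{C}\to D(k)$ which is exact and $k$-linear in each variable. Examples are the diagonal bimodule and the \emph{external products} of objects $a,b\in\cat{C}$:
\[
\one=\hom(-,-),\qquad a\boxtimes b=\hom(-,a)\otimes_k\hom(b,-).
\]
A morphism $a\to b$ induces a map $a\boxtimes b\to\one$ by composition.

\begin{DefIntro}\label{def:A}
Let $\cat{T}_d$ be the $d$-skeleton of the twisted arrow $\infty$-category of $\cat{C}$. The \emph{$d$th skeletal triangle} of $\cat{C}$ is the triangle of bimodules
\[
\Sigma^{-1}M_d\longrightarrow P_d\longrightarrow\one\xrightarrow{\ \xi\ }M_d,
\qquad\text{where}\quad
P_d=\colim_{(a\to b)\in\cat{T}_d}a\boxtimes b .
\]
\end{DefIntro}
\noindent
The summands of direct sums of external products form a contravariantly finite subcategory $\cat{X}$ of the homotopy category of bimodules. It is closed under $\Sigma$, so it is far from rigid. The skeletal triangle belongs to the relative structure which \cite{FJS} associates to $\cat{X}$, that is, $\xi$ vanishes on all maps from $\cat{X}$. We will see that $\xi$ is even invisible to the homotopy $d$-category, and yet is visible to negative $K$-theory.

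\subsection{Negative \texorpdfstring{$K$}{K}-groups and homotopy \texorpdfstring{$m$}{m}-categories}
Write $h_m\cat{C}$ for the homotopy $m$-category, obtained by $(m-1)$-truncating the mapping spaces of $\cat{C}$.

\begin{ThmIntro}[=Theorem~\ref{thm:main}]\label{thm:B}
Let $k$ be a field of characteristic $p>0$. Let $m\geq 3$ and $r$ be integers with
\[
(r+1)(p-1)>p(m+2).
\]
There are $k$-linear stable categories $\cat{A}_0$ and $\cat{A}_1$ such that
\[
h_m\cat{A}_0\simeq h_m\cat{A}_1
\qquad\text{and}\qquad
K_{-r}(\cat{A}_0)\not\cong K_{-r}(\cat{A}_1).
\]
In particular, the homotopy categories of $\cat{A}_0$ and $\cat{A}_1$ are triangle equivalent.
\end{ThmIntro}
\noindent
With $m=3$, this shows that $K_{-r}$ is not a triangulated invariant for $r\geq 10$ in any positive characteristic, and for $r\geq5$ when $p\geq 7$. Since $m$ is arbitrary, Antieau's conjecture fails at every level. It does not matter which stable structure is placed on a homotopy $m$-category, as long as it can be recovered from some higher homotopy $m'$-category.

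The following elementary bound shows that Theorem~\ref{thm:B} is close to optimal.

\begin{ThmIntro}[=Theorem~\ref{thm:upper}]\label{thm:C}
Let $r\geq0$. If two stable categories have equivalent homotopy $(r+2)$-categories, then their groups $K_{-r}$ are isomorphic.
\end{ThmIntro}
\noindent
For $r\geq5$ and $p>r+1$, Theorem~\ref{thm:B} applies with $m=r-2$. Hence the least $m$ for which $h_m$ always determines $K_{-r}$ satisfies $r-1\leq m\leq r+2$. We do not decide whether $K_{-1},\dots,K_{-4}$ are triangulated invariants, and our method says nothing about categories linear over a field of characteristic zero.

\subsection{Hochschild homology is additive up to an error term}
Theorem~\ref{thm:B} is deduced from a result about functors.

\begin{ThmIntro}[=Theorem~\ref{thm:functors}]\label{thm:D}
Let $\cat{C}$ be a $k$-linear stable category and let $d\geq1$. There are $k$-linear exact functors $F,G\colon\cat{C}\to\cat{D}$ to a stable category $\cat{D}$ with the following properties.
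\begin{enumerate}[(i)]
\item $F$ and $G$ are equivalent as functors $\cat{C}\to h_d\cat{D}$.
\item If $n(p-1)>p(d+1)$ and $x\in K_{-n}(\cat{C})$ has non-zero Dennis trace in $\HH_{-n}(\cat{C}/k)$, then $F_*x\neq G_*x$ in $K_{-n}(\cat{D})\otimes\BZ_{(p)}$.
\end{enumerate}
\end{ThmIntro}
\noindent
The functors are built from the skeletal triangle. To tell them apart, we use the genuine $C_p$-spectrum $\bT(N)$ formed by $\THH(\cat{C};N)$ and $\THH(\cat{C};N^{\otimes p})$. It is not exact in the bimodule $N$, but its failure to be exact is bounded.

\begin{ThmIntro}[=Theorem~\ref{thm:additivity}]\label{thm:E}
Let $P\to N\to M\to\Sigma P$ be a triangle of bimodules, where $P$ is the colimit of a diagram $(N_t)$ indexed by a simplicial set of dimension at most $d$. Then the cofibre of
\[
\colim_t\bT(N_t)\longrightarrow\fib\big(\bT(N)\to\bT(M)\big)
\]
is an iterated extension of at most $p(d+1)$ induced $C_p$-spectra.
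\end{ThmIntro}
\noindent
The Tate diagonal compares a class in degree $-n$ with its $p$th power in degree $-np$. When the gap $n(p-1)$ exceeds $p(d+1)$, the error term is too short to bridge it. This is the source of the inequalities above.

\subsection{Conventions}
Throughout, $k$ is a field of characteristic $p>0$. A \emph{stable category} is a small, idempotent complete, stable $\infty$-category; the $k$-linear ones are modelled by pretriangulated dg categories. We write $\Map$ for mapping spaces and $\hom$ for mapping complexes. A space is \emph{$j$-connected} if it is non-empty and its homotopy groups vanish in degrees at most $j$.

We write $K$ for non-connective $K$-theory. It preserves filtered colimits, and it sends $\cat{S}\to\cat{C}\to\Idem(\cat{C}/\cat{S})$ to a fibre sequence when $\cat{S}\subseteq\cat{C}$ is thick \cite{BGT}. Here $\Idem$ denotes idempotent completion.

\section{Homotopy \texorpdfstring{$m$}{m}-categories}

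This section collects the constructions which can be carried out knowing only a homotopy $m$-category. It ends with the proof of Theorem~\ref{thm:C}.

\subsection{Fundamentals}
We use the following standard facts; see \cite[Sec.~2.3.4]{HTT} and \cite{Rap}.
\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} The functor $h_m$ preserves finite products. It is left adjoint to the inclusion of the $\infty$-categories with $(m-1)$-truncated mapping spaces.
\item\label{H2} An essentially surjective functor induces an equivalence on $h_m$ if its maps on mapping spaces have $(m-1)$-connected fibres.
\item\label{H3} Up to equivalence, $\cat{C}\to h_m\cat{C}$ has the right lifting property for $\partial\Delta^q\subseteq\Delta^q$ when $q\leq m+1$.
\end{enumerate}
Part (ii) of the next lemma is due to Patchkoria and Pstr\k{a}gowski \cite[App.~A]{PP}.

\begin{lem}\label{lem:triangulated}
Let $\cat{C}$ and $\cat{C}'$ be stable categories with an equivalence $h_m\cat{C}\simeq h_m\cat{C}'$.
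\begin{enumerate}[(i)]
\item If $m\geq2$, then the equivalence matches the images of cofibre sequences. In particular, $K_0(\cat{C})\cong K_0(\cat{C}')$.
\item If $m\geq3$, then $h_1\cat{C}\simeq h_1\cat{C}'$ is a triangle equivalence.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Squares in $h_m\cat{C}$ lift to $\cat{C}$ by \ref{H3}, and likewise for $\cat{C}'$. By Yoneda's lemma, a square with initial vertex $x$, middle vertices $y,y'$ and final vertex $z$ is a pushout if and only if
\[
\pi_0\Map(z,w)\longrightarrow\pi_0\big(\Map(y,w)\times_{\Map(x,w)}\Map(y',w)\big)
\]
is bijective for all $w$. This condition depends only on the $1$-truncations of the mapping spaces. Zero objects are detected in $h_1$, so the claim follows.

(ii) By \ref{H3}, the functor $\Fun(\Delta^1\times\Delta^1,\cat{C})\to\Fun(\Delta^1\times\Delta^1,h_m\cat{C})$ is an equivalence on $h_1$, and diagrams of shape $\Delta^1\times\Delta^2$ lift to $\cat{C}$. The suspension functor and the triangles are defined by diagrams of these two shapes which consist of pushouts and have prescribed zero vertices \cite[Sec.~1.1.2]{HA}. Now apply (i).
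\end{proof}

\begin{lem}\label{lem:quotient}
Let $m\geq2$, and let $\cat{S}\subseteq\cat{C}$ and $\cat{S}'\subseteq\cat{C}'$ be thick subcategories of stable categories. An equivalence $h_m\cat{C}\simeq h_m\cat{C}'$ which matches $\cat{S}$ with $\cat{S}'$ induces an equivalence $h_m\Idem(\cat{C}/\cat{S})\simeq h_m\Idem(\cat{C}'/\cat{S}')$.
\end{lem}

\begin{proof}
The quotient $\cat{Q}=\cat{C}/\cat{S}$ is the localisation of $\cat{C}$ at the class $W$ of morphisms with cofibre in $\cat{S}$ \cite[Thm.~I.3.3]{NS}. By \ref{H1}, $h_m\cat{Q}$ is obtained from $h_m\cat{C}$ by universally inverting $W$ among $\infty$-categories with $(m-1)$-truncated mapping spaces. The given equivalence respects $W$ by Lemma~\ref{lem:triangulated}(i).

It remains to recover $h_m\Idem\cat{Q}$ from $h_m\cat{Q}$. Each of its objects is a retract of an object of $h_m\cat{Q}$, so it embeds fully faithfully in presheaves on $h_m\cat{Q}$, among the retracts of representables. Conversely, such a retract is determined up to equivalence by its idempotent in $h_1\cat{Q}$, and this idempotent splits in $h_1\Idem\cat{Q}$ by \cite[Lem.~1.2.4.6]{HA}. So the essential image consists of all retracts of representables.
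\end{proof}

\subsection{Categories of triples}
Let $B$ be a functor from $\cat{A}^{\op}\times\cat{B}$ to spaces. It classifies a bifibration $\cat{G}(B)\to\cat{A}\times\cat{B}$. The objects of $\cat{G}(B)$ are the triples $(a,b,\beta)$ with $\beta\in B(a,b)$, and
\[
\Map\big((a,b,\beta),(a',b',\beta')\big)=\Map(a,a')\times_{B(a,b')}\Map(b,b').
\]
When $\cat{A}=\cat{B}$, let $\cat{L}(B)$ be the pullback of $\cat{G}(B)$ along the diagonal. Its objects are the pairs $(a,\beta)$ with $\beta\in B(a,a)$, and its mapping spaces are the equalisers of $\Map(a,a')\rightrightarrows B(a,a')$.

\begin{lem}\label{lem:triples}
The map $B\to\tau_{\leq m}B$ induces equivalences $h_m\cat{G}(B)\simeq h_m\cat{G}(\tau_{\leq m}B)$ and $h_m\cat{L}(B)\simeq h_m\cat{L}(\tau_{\leq m}B)$.
\end{lem}

\begin{proof}
Both functors are essentially surjective. A fibre of either functor on a mapping space is the space of paths between two points in a fibre of some $B(a,b')\to\tau_{\leq m}B(a,b')$. These fibres are $m$-connected, so the path spaces are $(m-1)$-connected. Apply \ref{H2}.
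\end{proof}

\subsection{Cones}
For a stable category $\cat{S}$, let $\widehat{\cat{S}}\subseteq\Ind\cat{S}$ consist of the colimits of sequences in $\cat{S}$. It is a stable category with countable sums, so $K(\widehat{\cat{S}})=0$. The following construction is known; compare \cite{Tam,RSW}.

\begin{defnprop}\label{def:cone}
Let $\Phi\colon\cat{S}\to\cat{E}$ be a $k$-linear exact functor of stable categories, and extend it to Ind-completions. Put $B_\Phi(e,s)=\Map_{\Ind\cat{E}}(e,\Phi s)$ for $e\in\cat{E}$ and $s\in\widehat{\cat{S}}$. Then $\cat{G}(B_\Phi)$ is a $k$-linear stable category, and
\[
\iota\colon\cat{S}\to\cat{G}(B_\Phi),\qquad s\mapsto(\Phi s,s,\id)
\]
is fully faithful. The category $\Cone(\Phi)=\Idem(\cat{G}(B_\Phi)/\iota\cat{S})$ sits in a fibre sequence
\begin{equation}\label{eq:cone}
K(\cat{S})\xrightarrow{\ \Phi_*\ }K(\cat{E})\longrightarrow K(\Cone(\Phi)).
\end{equation}
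\end{defnprop}

\begin{proof}
The category $\cat{G}(B_\Phi)$ is the lax pullback of $\cat{E}\to\Ind\cat{E}\leftarrow\widehat{\cat{S}}$, and the formula for its mapping spaces shows that $\iota$ is fully faithful. It has a semiorthogonal decomposition with factors $\cat{E}$ and $\widehat{\cat{S}}$. Hence the projection to $\cat{E}$ is an equivalence on $K$-theory. Its composite with $\iota$ is $\Phi$, so \eqref{eq:cone} is the localisation sequence of $\iota$.
\end{proof}

\begin{prop}\label{prop:cone}
Let $m\geq2$. If $\Phi_0,\Phi_1\colon\cat{S}\to\cat{E}$ are equivalent as functors $\cat{S}\to h_{m+1}\cat{E}$, then $h_m\Cone(\Phi_0)\simeq h_m\Cone(\Phi_1)$.
\end{prop}

\begin{proof}
For $s\in\cat{S}$, the space $\tau_{\leq m}B_{\Phi_i}(e,s)$ is a mapping space of $h_{m+1}\cat{E}$. So the hypothesis identifies $\tau_{\leq m}B_{\Phi_0}$ with $\tau_{\leq m}B_{\Phi_1}$ on $\cat{E}^{\op}\times\cat{S}$. As functors of $s\in\Ind\cat{S}$, both preserve filtered colimits, because $e$ is compact and truncation preserves filtered colimits. The identification therefore extends to $\cat{E}^{\op}\times\widehat{\cat{S}}$.

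Lemma~\ref{lem:triples} now gives $h_m\cat{G}(B_{\Phi_0})\simeq h_m\cat{G}(B_{\Phi_1})$. On either side, $\iota\cat{S}$ consists of the triples $(e,s,\beta)$ with $s\in\cat{S}$ and $\beta$ invertible. The equivalence respects this condition, since it composes $\beta$ with an isomorphism $\Phi_0s\cong\Phi_1s$ of $h_1\cat{E}$. Apply Lemma~\ref{lem:quotient}.
\end{proof}

\subsection{An upper bound}

\begin{thm}[=Theorem~\ref{thm:C}]\label{thm:upper}
Let $r\geq0$. If $\cat{C}$ and $\cat{C}'$ are stable categories with $h_{r+2}\cat{C}\simeq h_{r+2}\cat{C}'$, then $K_{-r}(\cat{C})\cong K_{-r}(\cat{C}')$.
\end{thm}

\begin{proof}
We use induction on $r$. The case $r=0$ is Lemma~\ref{lem:triangulated}(i), so let $r\geq1$ and put $m=r+2$.

Let $\cat{H}\subseteq\Ind(h_m\cat{C})$ consist of the colimits of sequences in $h_m\cat{C}$. Sequences lift to $\cat{C}$, so $\widehat{\cat{C}}\to\cat{H}$ is essentially surjective. In both categories,
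\[
\Map\big(\colim_i x_i,\colim_j y_j\big)=\lim_i\colim_j\Map(x_i,y_j).
\]
Maps with $(m-1)$-connected fibres are closed under filtered colimits. By the Milnor sequence, a sequential limit of such maps has $(m-2)$-connected fibres. Thus $h_{m-1}\widehat{\cat{C}}\simeq h_{m-1}\cat{H}$ by \ref{H2}.

It follows that $h_{m-1}\widehat{\cat{C}}\simeq h_{m-1}\widehat{\cat{C}'}$, by an equivalence matching $\cat{C}$ with $\cat{C}'$. By Lemma~\ref{lem:quotient}, the categories $\Idem(\widehat{\cat{C}}/\cat{C})$ and $\Idem(\widehat{\cat{C}'}/\cat{C}')$ have equivalent homotopy $(r+1)$-categories. Their groups $K_{-(r-1)}$ are $K_{-r}(\cat{C})$ and $K_{-r}(\cat{C}')$, so the induction hypothesis applies.
\end{proof}

\section{The skeletal triangle}

Here we construct the functors of Theorem~\ref{thm:D} and prove part (i) of that theorem.

\begin{setup}\label{setup}
Let $\cat{C}$ be a $k$-linear stable category and let $d\geq1$. Let $\Tw(\cat{C})\to\cat{C}\times\cat{C}^{\op}$ be the right fibration classified by $\Map_{\cat{C}}$ \cite[Sec.~5.2.1]{HA}, and let $\cat{T}_d$ be the $d$-skeleton of the simplicial set $\Tw(\cat{C})$.
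\end{setup}

\subsection{Relative theory}
Let $B$ be a functor from $\cat{C}^{\op}\times\cat{C}$ to spaces. A natural transformation $\Map_{\cat{C}}\to B$ is the same thing as a section, over $\Tw(\cat{C})$, of the right fibration classified by $B$. For a bimodule $N$, Yoneda's lemma gives $\Map(a\boxtimes b,N)=\Omega^\infty N(a,b)$. Hence a map $P_d\to N$ is the same thing as a section over $\cat{T}_d$ for $B=\Omega^\infty N$. The map $P_d\to\one$ in Definition~\ref{def:A} is the one obtained by restricting the identity transformation of $\Map_{\cat{C}}=\Omega^\infty\one$ to $\cat{T}_d$.

Every map $a\boxtimes b\to\one$ comes from a vertex of $\cat{T}_d$, and so factors through $P_d$. Thus $\xi$ vanishes on all maps from $\cat{X}$. In the terminology of \cite[Sec.~2]{FJS}, the skeletal triangle is an $\fs_{\cat{X}}$-triangle. The higher simplices of $\cat{T}_d$ make this vanishing coherent.

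\begin{lem}\label{lem:ghost}
The maps $\xi,0\colon\one\to M_d$ induce homotopic natural transformations $\Map_{\cat{C}}\to\tau_{\leq d}\Omega^\infty M_d$.
\end{lem}

\begin{proof}
The composite $P_d\to\one\to M_d$ is null, so the two corresponding sections are homotopic over $\cat{T}_d$. Consider a section of a right fibration over $\partial\Delta^q$. The space of its extensions to $\Delta^q$ is either empty or a $q$-fold loop space of a fibre. If the fibres are $d$-truncated and $q>d$, then this space is empty or contractible. Induction over the skeleta shows that restricting sections from $\Tw(\cat{C})$ to $\cat{T}_d$ is a monomorphism of spaces. In particular, it is injective on $\pi_0$.
\end{proof}

\subsection{Defining \texorpdfstring{$F$ and $G$}{F and G}}
View $M_d$ as a $k$-linear exact functor $\cat{C}\to\Ind\cat{C}$, so that $M_d(a,b)=\hom(a,M_db)$. Put
\[
\cat{D}=\cat{L}(\Omega^\infty M_d).
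\]
This is the category of parametrised endomorphisms $f\colon c\to M_dc$, familiar from \cite{DM,LM}. It is the lax equaliser of two $k$-linear exact functors $\cat{C}\to\Ind\cat{C}$, so it is a $k$-linear stable category; see \cite[Sec.~II.1]{NS}. The maps $\xi$ and $0$ define $k$-linear exact functors
\begin{equation}\label{eq:FG}
F,G\colon\cat{C}\to\cat{D},\qquad F(c)=(c,\xi_c),\qquad G(c)=(c,0).
\end{equation}

\begin{prop}\label{prop:agree}
The functors $F$ and $G$ are equivalent as functors $\cat{C}\to h_d\cat{D}$.
\end{prop}

\begin{proof}
Both are composites of the functor $\cat{C}\to\cat{L}(\Map_{\cat{C}})$, $c\mapsto(c,\id_c)$, with a functor induced by a natural transformation $\Map_{\cat{C}}\to\Omega^\infty M_d$. By Lemma~\ref{lem:ghost}, they become equivalent in $\cat{L}(\tau_{\leq d}\Omega^\infty M_d)$. By Lemma~\ref{lem:triples}, this $\infty$-category has the same homotopy $d$-category as $\cat{D}$.
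\end{proof}

\section{The additivity formula with error term}

This section proves Theorem~\ref{thm:E} and uses it to finish the proof of Theorem~\ref{thm:D}.

\subsection{Spectra with an action of \texorpdfstring{$C_p$}{Cp}}
A spectrum with $C_p$-action is \emph{induced} if it has the form $C_{p+}\otimes Y$. It has \emph{length at most $\ell$} if it has a filtration with $\ell$ steps whose subquotients are induced. Lengths are subadditive in extensions.

Let $J$ be the cofibre of $C_{p+}\otimes\BS\to\BS$, and let $\alpha\colon\BS\to J$ be the canonical map. The underlying spectrum of $J$ is a sum of copies of $\Sigma\BS$, and the underlying map of $\alpha$ is null. The Tate construction vanishes on induced objects, so $\alpha$ induces an equivalence $B^{tC_p}\simeq(J\otimes B)^{tC_p}$ for every $B$. The next lemma is the usual ghost lemma \cite{Chr} for the relative structure defined by the induced objects.

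\begin{lem}\label{lem:length}
If $Q$ has length at most $\ell$, then $\alpha^{\otimes\ell}\otimes Q\colon Q\to J^{\otimes\ell}\otimes Q$ is null.
\end{lem}

\begin{proof}
If $Y$ is induced, then $\alpha\otimes Y$ is null by adjunction. In general, take a triangle $Q'\to Q\to Y$ with $Y$ induced and $Q'$ of length at most $\ell-1$. The map $\alpha\otimes Q$ becomes null in $J\otimes Y$, so it factors through $J\otimes Q'$. By induction, $\alpha^{\otimes(\ell-1)}$ is null on $Q'$, and hence on $J\otimes Q'$.
\end{proof}

We describe a \emph{genuine $C_p$-spectrum} as a triple $(A,B,\varphi)$, consisting of a spectrum $A$, a spectrum $B$ with $C_p$-action, and a map $\varphi\colon A\to B^{tC_p}$. These triples form a stable $\infty$-category in which colimits and fibres are computed on $A$ and $B$. The fixed point functor
\[
\Gamma(A,B,\varphi)=A\times_{B^{tC_p}}B^{hC_p}
\]
is exact, and there is a fibre sequence $B_{hC_p}\to\Gamma(A,B,\varphi)\to A$. We identify a spectrum $Q$ with $C_p$-action with the triple $(0,Q,0)$.

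\subsection{Hochschild homology with coefficients}
A \emph{pair} $(\cat{A},N)$ consists of a small category enriched in spectra, such as a ring spectrum or a stable category, and an $\cat{A}$-bimodule. A morphism $(\cat{A},N)\to(\cat{A}',N')$ is a functor $U$ together with a map of bimodules $N\to N'(U-,U-)$. There is a functor from pairs to genuine $C_p$-spectra,
\[
\bT(\cat{A};N)=\big(\THH(\cat{A};N),\ \THH(\cat{A};N\otimes_{\cat{A}}\cdots\otimes_{\cat{A}}N),\ \varphi\big),
\]
with $p$ factors in the second entry. The group $C_p$ acts by rotation, and $\varphi$ is induced by the Tate diagonals of the terms of the cyclic bar construction. This functor goes back to Lindenstrauss and McCarthy \cite{LM}; see \cite{CLMPZ} for spectral categories and \cite{KMN} for the description by Tate diagonals. We use the following properties, for which see these references and \cite{BGT,NS}.

\begin{enumerate}[label=(T\arabic*)]
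\item\label{T1} The functor
\[
T(N_1,\dots,N_p)=\THH(\cat{A};N_1\otimes_{\cat{A}}\cdots\otimes_{\cat{A}}N_p)
\]
preserves colimits in each variable, as does $\THH(\cat{A};-)$. It is coherently invariant under cyclic permutations, and this gives the action on $T(N,\dots,N)$.
\item\label{T2} For an $\cat{A}$-$\cat{B}$-bimodule $Y$ and a $\cat{B}$-$\cat{A}$-bimodule $Y'$, there is an equivalence $\bT(\cat{A};Y\otimes_{\cat{B}}Y')\simeq\bT(\cat{B};Y'\otimes_{\cat{A}}Y)$, natural in $Y$ and $Y'$. It arises by realising one bisimplicial bar construction in two orders. For $k$-linear data, the same construction applies to $\HH(-/k)$, compatibly with the map $\THH\to\HH(-/k)$.
\item\label{T3} For a spectrum $V$, we have $\bT(\BS;V)=(V,V^{\otimes p},\Delta_p)$, where $\Delta_p$ is the Tate diagonal.
\item\label{T4} For a stable category $\cat{A}$, there is a natural map $\operatorname{tr}\colon K(\cat{A})\to\Gamma\bT(\cat{A};\one)$ whose composite with the projection to $\THH(\cat{A})$ is the Dennis trace. It is the cyclotomic trace followed by $\mathrm{TC}\to\mathrm{TR}^2$.
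\end{enumerate}
In Setup~\ref{setup}, we abbreviate $\bT(\cat{C};N)$ to $\bT(N)$. Note that $\bT(0)=0$.

\subsection{The error term}

\begin{thm}[=Theorem~\ref{thm:E}]\label{thm:additivity}
Let $\cat{T}$ be a simplicial set of dimension at most $d$, let $(N_t)_{t\in\cat{T}}$ be a diagram of bimodules with colimit $P$, and let $P\to N\to M\to\Sigma P$ be a triangle. Then the composite
\[
\colim_{t\in\cat{T}}\bT(N_t)\longrightarrow\bT(P)\longrightarrow\fib\big(\bT(N)\to\bT(M)\big)
\]
has cofibre $(0,Q,0)$, where $Q$ has length at most $p(d+1)$.
\end{thm}

\begin{proof}
By \ref{T1}, both maps are equivalences on first components. We bound the lengths of the cofibres on second components.

For the first map, \ref{T1} gives an equivariant equivalence
\[
T(P,\dots,P)\simeq\colim_{(t_1,\dots,t_p)\in\cat{T}^p}T(N_{t_1},\dots,N_{t_p}),
\]
where $C_p$ rotates the factors of $\cat{T}^p$. The source of the first map is the colimit over the diagonal $\cat{T}\subseteq\cat{T}^p$. A simplex of $\cat{T}^p$ is fixed by $C_p$ exactly when it lies in the diagonal. As $p$ is prime, all other simplices are permuted freely. Since $\cat{T}^p$ has dimension at most $pd$, it is obtained from the diagonal by attaching free orbits of $q$-simplices for $q=0,\dots,pd$ in turn. At each stage, the cofibre of the map on colimits is a direct sum indexed by the attached simplices, with $C_p$ permuting the summands freely. It is therefore induced. So the first cofibre has length at most $pd+1$.

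For the second map, apply $T$ to $p$ copies of $P\to N$. This gives a cube indexed by the subsets $I\subseteq\{1,\dots,p\}$, with $N$ in the positions belonging to $I$ and $P$ elsewhere. Let $E_j$ be the colimit over the subsets with $|I|\leq j$. We obtain an equivariant filtration
\[
T(P,\dots,P)=E_0\to E_1\to\dots\to E_p=T(N,\dots,N).
\]
The quotient $E_j/E_{j-1}$ is the direct sum, over the subsets $I$ with $|I|=j$, of the values of $T$ with $M$ in the positions belonging to $I$ and $P$ elsewhere. The case $j=p$ shows that $E_{p-1}$ is the fibre of $T(N,\dots,N)\to T(M,\dots,M)$. For $0<j<p$, the group $C_p$ permutes the subsets freely, so $E_j/E_{j-1}$ is induced. Thus the second cofibre has length at most $p-1$.

The two bounds add up to $p(d+1)$.
\end{proof}

\subsection{Telling \texorpdfstring{$F$ and $G$}{F and G} apart}
We continue in Setup~\ref{setup}. The first lemma isolates the degree count.

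\begin{lem}\label{lem:pole}
Let $L$ be $\Sigma^{-np}\BF_p$ with trivial action. There is an equivariant map from the second component of $\bT(k;\Sigma^{-n}k)$ to $L$ such that the resulting map
\[
k\cong\pi_{-n}\THH(k;\Sigma^{-n}k)\xrightarrow{\ \varphi'\ }\pi_{-n}L^{tC_p}
\]
satisfies $\varphi'(1)\neq0$. If $\ell<n(p-1)$, then the image of $\varphi'(1)$ in $\pi_{-n}(J^{\otimes\ell}\otimes L)^{tC_p}$ does not lift to $\pi_{-n}(J^{\otimes\ell}\otimes L)^{hC_p}$.
\end{lem}

\begin{proof}
The second component has underlying spectrum $\Sigma^{-np}\THH(k)$. Its lowest homotopy group is $k$, in degree $-np$. A generator of $C_p$ acts on this group by the sign $(-1)^{n(p-1)}$, which equals $1$ in $k$. Define the map to $L$ as the truncation to this group, followed by an $\BF_p$-linear retraction $k\to\BF_p$.

Consider the unit map of pairs $(\BS,\Sigma^{-n}\BS)\to(k,\Sigma^{-n}k)$. The induced equivariant map $(\Sigma^{-n}\BS)^{\otimes p}\to L$ is determined by its effect on $\pi_{-np}$, so it is the Hurewicz map to $\BF_p\otimes(\Sigma^{-n}\BS)^{\otimes p}\simeq L$. By \ref{T3}, the class $\varphi'(1)$ is therefore the value at $V=\Sigma^{-n}\BS$ of the natural transformation
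\[
V\xrightarrow{\ \Delta_p\ }(V^{\otimes p})^{tC_p}\longrightarrow(\BF_p\otimes V^{\otimes p})^{tC_p}.
\]
Its source and target are exact in $V$; see \cite[Prop.~III.1.1]{NS} and its proof. So $\varphi'(1)$ is the $n$-fold desuspension of the value at $V=\BS$. That value is the unit of $\BF_p^{tC_p}$, which is non-zero.

The map $L^{tC_p}\to(J^{\otimes\ell}\otimes L)^{tC_p}$ is an equivalence, so the image of $\varphi'(1)$ is non-zero too. On the other hand, the homotopy of $J^{\otimes\ell}\otimes L$ is concentrated in degree $\ell-np<-n$. Hence $\pi_{-n}(J^{\otimes\ell}\otimes L)^{hC_p}=0$.
\end{proof}

\begin{prop}\label{prop:survive}
Suppose that $n(p-1)>p(d+1)$. If $w\in\pi_{-n}\Gamma\bT(\one)$ has non-zero image in $\HH_{-n}(\cat{C}/k)$, then $\xi_*w\neq0$ in $\pi_{-n}\Gamma\bT(M_d)$.
\end{prop}

\begin{proof}
Put $\ell=p(d+1)$, write $t=(a_t\to b_t)$ for $t\in\cat{T}_d$, and let
\[
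\bZ=\colim_{t\in\cat{T}_d}\bT(a_t\boxtimes b_t),\qquad\bW=\fib\big(\bT(\one)\to\bT(M_d)\big).
\]
Both have first component $\THH(\cat{C};P_d)$. Assume for a contradiction that $\xi_*w=0$. Then $w$ lifts to some $\widetilde w\in\pi_{-n}\Gamma\bW$. Let $y\in\pi_{-n}\THH(\cat{C};P_d)$ be the first component of $\widetilde w$. By hypothesis, $y$ has non-zero image in $\HH_{-n}(\cat{C}/k)$.

\emph{Step 1: removing the error term.}
Define an exact endofunctor of genuine $C_p$-spectra by
\[
R(A,B,\varphi)=\big(A,\ J^{\otimes\ell}\otimes B,\ (\alpha^{\otimes\ell}\otimes B)^{tC_p}\circ\varphi\big).
\]
There is a natural transformation $\id\to R$ which is the identity on first components. By Theorem~\ref{thm:additivity}, the cofibre of $\bZ\to\bW$ is $(0,Q,0)$ with $Q$ of length at most $\ell$. By Lemma~\ref{lem:length}, the map $(0,Q,0)\to R(0,Q,0)$ is null. So the image of $\widetilde w$ in $\pi_{-n}\Gamma R\bW$ lifts to an element
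\[
z\in\pi_{-n}\Gamma R\bZ,
\]
and the first component of $z$ is $y$.

\emph{Step 2: reducing to the ground field.}
Put $V_t=\hom(b_t,a_t)$, and let $V=\colim_tV_t$ in $D(k)$. We have $\hom(b_t,-)\otimes_{\cat{C}}\hom(-,a_t)\simeq V_t$. Hence \ref{T2} gives $\bT(a_t\boxtimes b_t)\simeq\bT(k;V_t)$, naturally in $t$. This yields a map
\[
\bZ\simeq\colim_t\bT(k;V_t)\longrightarrow\bT(k;V),
\]
which is an equivalence on first components. By the last sentence of \ref{T2}, it identifies the map $\THH(\cat{C};P_d)\to\HH(\cat{C}/k;P_d)$ with the canonical map $\THH(k;V)\to V$. The image of $y$ in $\HH_{-n}(\cat{C}/k)$ factors through $\HH_{-n}(\cat{C}/k;P_d)$, so $y$ has non-zero image in $\pi_{-n}V$.

Choose a $k$-linear map $V\to\Sigma^{-n}k$ sending this image to $1$. The resulting map $\bZ\to\bT(k;\Sigma^{-n}k)$ sends $y$ to $1\in\pi_{-n}\THH(k;\Sigma^{-n}k)$.

\emph{Step 3: the contradiction.}
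Composing with the map of Lemma~\ref{lem:pole} gives
\[
\bZ\longrightarrow\big(\THH(k;\Sigma^{-n}k),\ L,\ \varphi'\big).
\]
Apply $\Gamma R$ to this map. The image of $z$ has first component $1$. By the definition of $\Gamma$, its second component is a lift of the image of $\varphi'(1)$ to $\pi_{-n}(J^{\otimes\ell}\otimes L)^{hC_p}$. Since $\ell<n(p-1)$, this contradicts Lemma~\ref{lem:pole}.
\end{proof}

\begin{thm}[=Theorem~\ref{thm:D}]\label{thm:functors}
The functors \eqref{eq:FG} are equivalent as functors $\cat{C}\to h_d\cat{D}$. If $n(p-1)>p(d+1)$ and $x\in K_{-n}(\cat{C})$ has non-zero Dennis trace in $\HH_{-n}(\cat{C}/k)$, then $F_*x\neq G_*x$ in $K_{-n}(\cat{D})\otimes\BZ_{(p)}$.
\end{thm}

\begin{proof}
The first claim is Proposition~\ref{prop:agree}. Let $U\colon\cat{D}\to\cat{C}$ be the forgetful functor. The tautological natural transformation $U\to M_dU$, whose value at $(c,f)$ is $f$, defines a morphism of pairs $(\cat{D},\one)\to(\cat{C},M_d)$. Its composites with the morphisms $(\cat{C},\one)\to(\cat{D},\one)$ given by $F$ and $G$ are $(\id,\xi)$ and $(\id,0)$. By \ref{T4}, the homomorphism
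\[
K_{-n}(\cat{D})\xrightarrow{\ \operatorname{tr}\ }\pi_{-n}\Gamma\bT(\cat{D};\one)\longrightarrow\pi_{-n}\Gamma\bT(\cat{C};M_d)
\]
therefore sends $F_*x$ to $\xi_*\operatorname{tr}(x)$. It sends $G_*x$ to zero, because $(\id,0)$ factors through the pair $(\cat{C},0)$. Proposition~\ref{prop:survive} shows that $\xi_*\operatorname{tr}(x)\neq0$.

Finally, both components $A$ and $B$ of $\bT(\cat{C};M_d)$ are $p$-local, since the values of $M_d$ are. The fibre sequence $B_{hC_p}\to\Gamma\bT(\cat{C};M_d)\to A$ shows that $\pi_{-n}\Gamma\bT(\cat{C};M_d)$ is a $\BZ_{(p)}$-module. So $F_*x$ and $G_*x$ remain different after localising at $p$.
\end{proof}

\section{The counterexamples}

To prove Theorem~\ref{thm:B}, we need a class to which Theorem~\ref{thm:functors} applies. We also need to turn two different homomorphisms into two non-isomorphic groups. We treat these points in turn.

\subsection{A class with non-zero trace}

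\begin{lem}\label{lem:class}
Let $n\geq1$, and let $X\subseteq\mathbb{P}^{n+1}_k$ be the union of the $n+2$ coordinate hyperplanes. Then $K_{-n}(X)\cong\BZ$, and a generator has non-zero Dennis trace in $\HH_{-n}(X/k)$.
\end{lem}

\begin{proof}
Let $I$ range over the non-empty proper subsets of $\{0,\dots,n+1\}$. These are the faces of $\partial\Delta^{n+1}\simeq S^n$.

A noetherian scheme of dimension $n$ satisfies $K_i(X)\cong K_i(X\times\mathbb{A}^j)$ for all $i\leq-n$ and all $j$ \cite[Thm.~B]{KST}. Hence $K_{-n}(X)\cong KH_{-n}(X)$, where $KH$ is homotopy $K$-theory \cite{Wei}. The latter satisfies descent for finite closed covers and agrees with $K$ on regular schemes \cite{Wei}. So $KH(X)=\lim_IK(H_I)$, where $H_I\cong\mathbb{P}_k^{n+1-|I|}$ is the intersection of the hyperplanes indexed by $I$. Each $K(H_I)$ is connective, so the descent spectral sequence identifies $KH_{-n}(X)$ with the cokernel of the \v{C}ech differential
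\[
\bigoplus_{|I|=n}K_0(\mathbb{P}^1_k)\longrightarrow\bigoplus_{|I|=n+1}K_0(k).
\]
Restriction to a point is given by the rank. The cokernel is therefore $H^n(S^n;\BZ)\cong\BZ$.

Next, let $X_I\subseteq X$ be the affine open subscheme on which the coordinates indexed by $I$ are invertible. There is no point of $X$ at which all coordinates are invertible, so Zariski descent \cite{TT} gives $K(X)=\lim_IK(X_I)$. The structure maps $X_I\to\operatorname{Spec}k$ and the Dennis trace give maps
\[
\lim_IK(k)\longrightarrow K(X)\longrightarrow\HH(X/k)\longrightarrow\lim_I\HH(X_I/k)\longrightarrow\lim_I\mathcal{O}(X_I).
\]
The composite is the limit of the maps $K(k)\to k\subseteq\mathcal{O}(X_I)$, where $K(k)\to k$ sends $[k]$ to $1$. Taking constant terms of Laurent polynomials gives retractions $\mathcal{O}(X_I)\to k$, which are compatible with restriction. After composing with them, the map on $\pi_{-n}$ is $H^n(S^n;K_0(k))\to H^n(S^n;k)$, which is non-zero. So the Dennis trace is non-zero on $K_{-n}(X)$, and hence on a generator.
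\end{proof}

\subsection{Inverting primes}
For an integer $q\geq2$, let $\Lambda_q$ be the colimit of the unital maps $k\to M_q(k)\to M_{q^2}(k)\to\cdots$. For a $k$-linear stable category $\cat{A}$, put
\[
\cat{A}[1/q]=\cat{A}\otimes_k\Perf(\Lambda_q).
\]
Both $K$ and $\HH(-/k)$ are Morita invariant and preserve filtered colimits. Hence $\cat{A}\to\cat{A}[1/q]$ inverts $q$ on their homotopy groups. Note also that $\Lambda_{q_1q_2}\cong\Lambda_{q_1}\otimes_k\Lambda_{q_2}$.

The next lemma is a form of the classical construction of indecomposable torsion-free groups of rank two \cite{Fuc}.

\begin{lem}\label{lem:groups}
Let $q_1,q_2$ be distinct primes different from $p$, and put $q=q_1q_2$. Let $\mathfrak{a}\subseteq p\BZ[1/q]$ be an ideal of $\BZ[1/q]$. Then the groups
\[
H_0=\BZ[1/q_1]\oplus\BZ[1/q_2]\qquad\text{and}\qquad H_1=\{(u,v)\in H_0\mid u+v\in\mathfrak{a}\}
\]
are not isomorphic, and neither has a non-zero $q$-divisible subgroup.
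\end{lem}

\begin{proof}
The largest $q_i$-divisible subgroup of $H_0$ is the summand $\BZ[1/q_i]$. This gives the last claim, and shows that $H_0$ is generated by a $q_1$-divisible and a $q_2$-divisible subgroup. A $q_i$-divisible subgroup of $H_1$ lies in the summand $\BZ[1/q_i]$, and hence in $\BZ[1/q_i]\cap\mathfrak{a}\subseteq p\BZ[1/q_i]$. So two such subgroups generate a subgroup of $pH_0$. But $(1,-1)$ lies in $H_1$ and not in $pH_0$.
\end{proof}

\subsection{The two enhancements}

\begin{thm}[=Theorem~\ref{thm:B}]\label{thm:main}
Let $m\geq3$ and suppose that $(r+1)(p-1)>p(m+2)$. There are $k$-linear stable categories $\cat{A}_0$ and $\cat{A}_1$ with $h_m\cat{A}_0\simeq h_m\cat{A}_1$ and $K_{-r}(\cat{A}_0)\not\cong K_{-r}(\cat{A}_1)$. Their homotopy categories are triangle equivalent.
\end{thm}

\begin{proof}
Put $n=r+1$ and $d=m+1$, so that $n(p-1)>p(d+1)$. Take $X$ as in Lemma~\ref{lem:class} and $q_1,q_2,q$ as in Lemma~\ref{lem:groups}. Let
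\[
\cat{S}=\Perf(X)[1/q_1]\times\Perf(X)[1/q_2],\qquad\cat{C}=\Perf(X)[1/q],
\]
and let $i\colon\cat{S}\to\cat{C}$ be the direct sum of the two canonical functors. On $K_{-n}$, the functor $i$ induces the map
\[
H_0=\BZ[1/q_1]\oplus\BZ[1/q_2]\longrightarrow\BZ[1/q],\qquad(u,v)\mapsto u+v .
\]
Since $q$ is invertible in $k$, the class $x=1\in K_{-n}(\cat{C})$ has non-zero Dennis trace in $\HH_{-n}(\cat{C}/k)$.

Let $F,G\colon\cat{C}\to\cat{D}$ be as in Theorem~\ref{thm:functors}, and let $j\colon\cat{D}\to\cat{E}=\cat{D}[1/q]$ be the canonical functor. Define
\[
\Phi_0=j\circ(G\oplus\Sigma G)\circ i,\qquad\Phi_1=j\circ(F\oplus\Sigma G)\circ i,
\]
and put $\cat{A}_0=\Cone(\Phi_0)$ and $\cat{A}_1=\Cone(\Phi_1)$.

The functors $F$ and $G$ are equivalent in $h_{m+1}\cat{D}$, and the direct sum functor descends to $h_{m+1}\cat{D}$ by \ref{H1}. So $\Phi_0$ and $\Phi_1$ are equivalent as functors $\cat{S}\to h_{m+1}\cat{E}$. Proposition~\ref{prop:cone} gives $h_m\cat{A}_0\simeq h_m\cat{A}_1$, and Lemma~\ref{lem:triangulated}(ii) gives the triangle equivalence.

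We now compare the $K$-groups. Suspension acts by $-1$ on $K$-theory, so $\Phi_0$ induces zero on $K_{-n}$. The functor $\Phi_1$ induces
\[
(u,v)\mapsto(u+v)\delta,\qquad\text{where}\quad\delta=j_*(F_*x-G_*x)\in K_{-n}(\cat{E})=K_{-n}(\cat{D})[1/q].
\]
By Theorem~\ref{thm:functors}, $\delta$ is non-zero after localising at $p$. Its annihilator $\mathfrak{a}\subseteq\BZ[1/q]$ is therefore contained in $p\BZ[1/q]$. So the kernels of $K_{-n}(\Phi_0)$ and $K_{-n}(\Phi_1)$ are the groups $H_0$ and $H_1$ of Lemma~\ref{lem:groups}. For $\nu=0,1$, the fibre sequence \eqref{eq:cone} gives an exact sequence
\[
K_{-r}(\cat{E})\longrightarrow K_{-r}(\cat{A}_\nu)\longrightarrow H_\nu\longrightarrow0 .
\]
The group $K_{-r}(\cat{E})$ is $q$-divisible, and $H_\nu$ has no non-zero $q$-divisible subgroup. Hence $H_\nu$ is the quotient of $K_{-r}(\cat{A}_\nu)$ by its largest $q$-divisible subgroup. An isomorphism $K_{-r}(\cat{A}_0)\cong K_{-r}(\cat{A}_1)$ would thus give $H_0\cong H_1$, contrary to Lemma~\ref{lem:groups}.
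\end{proof}

\end{document}
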